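\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\dG}{d\Gamma}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\newcommand{\sd}{\mathsf d}
\newcommand{\ftf}{f^{\rm TF}}
\newcommand{\dm}{\,d\mathfrak m}

\title[The oscillator strengths of large atoms]{The oscillator strength distribution of large atoms and Bloch's law for the mean excitation energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

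\begin{document}

\begin{abstract}
We prove that the dipole oscillator strengths of a neutral atom, at excitation energies of the order of the atomic number $Z$, have a limiting distribution as $Z\to\infty$. The limit is a spectral measure of the linearized Vlasov dynamics of the Thomas-Fermi atom. As a consequence, the mean excitation energy is asymptotically proportional to $Z$, as predicted by Bloch in 1933.
\end{abstract}

\maketitle

\section{Introduction}

A fast charged particle passing through matter loses energy at a rate given by Bethe's formula \cite{Bethe}. The structure of the target atoms enters this formula through one number, their mean excitation energy $I$. In 1933 Bloch \cite{Bloch} argued, from a fluid model built on Thomas-Fermi theory, that $I$ is proportional to the atomic number $Z$, and the rule $I\approx 10Z$ eV is still in common use for heavy elements. Behind it lies a stronger prediction: the absorption spectra of all heavy atoms should follow a single curve when energy is measured in units of $Z$. In this paper we derive both statements from the non-relativistic many-body Schr\"odinger operator.

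In units where $\hbar=2m=e=1$, the neutral atom is described by
$$
H_Z=\sum_{i=1}^Z\Big(-\Delta_i-\frac Z{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}
\quad\text{on }\bigwedge^Z L^2(\R^3,\mathbb C^2).
$$
Let $E_Z$ be the ground state energy and $\Psi$ any normalized ground state. With the dipole operator $\mathfrak d=\sum_i x_{i,3}$, the oscillator strength distribution $\nu_Z$ is the measure on $(0,\infty)$ given by
$$
\int F\,d\nu_Z=\frac1Z\Big\langle \mathfrak d\Psi,(H_Z-E_Z)\,F\Big(\frac{H_Z-E_Z}Z\Big)\mathfrak d\Psi\Big\rangle .
$$
Up to constants, it is the photoabsorption cross section in the dipole approximation. By the Thomas-Reiche-Kuhn sum rule it has total mass one. The mean excitation energy $I_Z$ is defined by
$$
\log I_Z=\int\log(Z\omega)\,d\nu_Z(\omega).
$$

The limit of $\nu_Z$ is built from the Thomas-Fermi density $\rho$ and potential $\Phi=|x|^{-1}-\rho*|x|^{-1}$ of the neutral atom with unit nuclear charge. The Fermi surface of this atom and its Liouville measure are
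$$
\Sigma=\{(x,p):x\ne0,\ p^2=\Phi(x)\},\qquad d\sigma=\frac2{(2\pi)^3}\,\delta(p^2-\Phi(x))\,dx\,dp.
$$
On $L^2(\Sigma,d\sigma)$ we consider the generator of the classical motion and the Coulomb operator,
$$
\cD=2p\cdot\nabla_x+\nabla\Phi\cdot\nabla_p,\qquad (Gu)(x)=\int_\Sigma\frac{u(y,p)}{|x-y|}\,d\sigma(y,p).
$$
We shall see that $\cD$ is skew-adjoint and that $G$ is bounded and non-negative. Hence
$$
\cL=\cD^*(1+G)\cD
$$
is a non-negative self-adjoint operator. The equation $\partial_t^2u=-\cL u$ is the linearized Vlasov equation for the part of a deformation of the Fermi surface that is odd in $p$. We define a probability measure $\nu$ and a number $I_\infty$ by
$$
\int F\,d\nu=2\langle p_3,F(\cL^{1/2})p_3\rangle,\qquad \log I_\infty=\int\log\omega\,d\nu(\omega).
$$

The physics literature on this problem is large. Bloch's fluid model was studied in detail by Ball, Wheeler and Firemen \cite{BWF}. The collisionless kinetic description, which is the semiclassical form of the random phase approximation and is the one that appears here, is reviewed in \cite{KLS}. Rigorous work on large atoms has concentrated on ground states. It covers the energy through order $Z^{5/3}$ \cite{Lieb81,FS94,Ivrii}, the distribution of angular momentum \cite{BFHS} and, very recently, uniform bounds on the ionization energy and the outer radius \cite{OAI}. The random phase approximation has been justified for the homogeneous Fermi gas on a torus, both for the correlation energy and for suitably prepared collective excitations, see \cite{BNPSS21,BNPSS22,CHN}. Derivations of the nonlinear Vlasov equation, such as \cite{NS,CLS}, concern disturbances of macroscopic size. They do not determine oscillator strengths, for which the limit of a weak field must be taken before the limit of many particles. We know of no earlier proof that $\nu_Z$ or $I_Z/Z$ converges.

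To state the result we use the transforms
$$
S_Z(\eta)=\int\frac{\eta^2}{\eta^2+\omega^2}\,d\nu_Z(\omega),\qquad S(\eta)=\int\frac{\eta^2}{\eta^2+\omega^2}\,d\nu(\omega).
$$
Up to a factor, $S_Z$ is the polarizability of the atom at imaginary frequency.

\begin{thm}\label{thm:main}
We have $0<I_\infty<\infty$. There are constants $c,C>0$ such that, for every $Z$ and every choice of ground state,
\begin{equation}\label{eq:mainS}
\sup_{\eta>0}|S_Z(\eta)-S(\eta)|\le CZ^{-c}
\end{equation}
and
\begin{equation}\label{eq:mainI}
|I_Z/Z-I_\infty|\le CZ^{-c}.
\end{equation}
In particular, $\nu_Z$ converges weakly to $\nu$.
\end{thm}

Bloch's scaling is thus correct, and the constant is that of the kinetic equation. The term $G$ survives in the limit, so the electrons respond collectively. We make no attempt to optimize $c$ or to evaluate $I_\infty$ numerically.

The starting point of the proof is the idea by which Bjerg, Fournais, Hearnshaw and Solovej \cite{BFHS} found the angular momentum distribution. After subtracting the energy of the Thomas-Fermi mean-field operator, what remains of the atomic energy is a small sum of non-negative terms. A shift of the chemical potential then limits the number of missing electrons, and a sum rule limits the number of additional ones. We apply this idea to spectral windows around the Fermi level in place of angular momentum sectors, and to all low-lying states rather than to the ground state alone. The resulting bounds on particles and holes turn out to be strong enough to linearize the Heisenberg equation of motion, with an error smaller than the amplitude of a single excitation.

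Section~\ref{sec:tf} treats the limiting problem and Section~\ref{sec:mf} the mean-field operator. The energy excess is estimated in Section~\ref{sec:excess}, the equation of motion is linearized in Section~\ref{sec:motion}, and the theorem is proved in Section~\ref{sec:osc}. The one deep result that we quote is the density estimate of Fefferman and Seco in Theorem~\ref{thm:FS}.

\section{Thomas-Fermi dynamics}\label{sec:tf}

We recall from \cite{Lieb81} that $\int\rho=1$, $\Phi^{3/2}=3\pi^2\rho$ and $\Phi\le|x|^{-1}$. The potential $\Phi$ is radial and comparable to $\min\{|x|^{-1},|x|^{-4}\}$, and its derivatives of order $n$ are bounded by $C_n|x|^{-n}\Phi$. We write $V(x)=|x|^{-1}$ and fix a radial function $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$, such that $\chi$ and $(1-\chi^2)^{1/2}$ are smooth.

Put $r=|x|$, $q=x\cdot p$, $\lambda=|x\times p|$ and $W(r)=r^2\Phi(r)$. On $\Sigma$ we have
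\begin{equation}\label{eq:lambda}
\lambda^2=W(r)-q^2\le C\min\{r,r^{-2}\}.
\end{equation}
Since $\lambda$ is conserved, an orbit with $\lambda>0$ stays in a compact subset of $\Sigma$. The flow is therefore defined almost everywhere for all times. It preserves $\sigma$, and $\cD$ is understood as its skew-adjoint generator.

Let $\ftf=2(2\pi)^{-3}1(p^2<\Phi)$ and $\{b,a\}=\nabla_pb\cdot\nabla_xa-\nabla_xb\cdot\nabla_pa$. For real smooth $a,b$, one of them compactly supported in $x\neq0$, and for functions $\phi$ of $x$ alone, integration by parts and integration in $p$ give
\begin{equation}\label{eq:bracket}
\int\{b,a\}\ftf\,dx\,dp=\langle b,\cD a\rangle,\qquad \|\cD\phi\|^2=2\int\rho|\nabla\phi|^2 .
\end{equation}
We abbreviate $M=1+G$ and $g=\cD x_3=2p_3$. Then $\|g\|^2=2$.

\begin{lm}\label{lm:classical}
The operators $G\ge0$ and $\cD G$ are bounded. For $\eta>0$,
\begin{equation}\label{eq:Sres}
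S(\eta)=\frac\eta2\langle g,(\eta-\cD M)^{-1}g\rangle,\qquad S(\eta)\le C\eta,\qquad 1-S(\eta)\le C\eta^{-1}.
\end{equation}
\end{lm}

\begin{proof}
Write $Gu=V*\rho_u$, where $\rho_u$ is the $x$-marginal of $u\,d\sigma$. The marginal of $d\sigma$ is a multiple of $\Phi^{1/2}$, so $\int\Phi^{-1/2}|\rho_u|^2\le C\|u\|^2$. Hardy's inequality gives $0\le\langle u,Gu\rangle\le C\int|x|^2|\rho_u|^2\le C\|u\|^2$. By \eqref{eq:bracket} and the Stein-Weiss inequality \cite{SW},
$$
\|\cD Gu\|^2\le C\int|x|^{-3/2}\big(|\cdot|^{-2}*|\rho_u|\big)^2\le C\int|x|^{1/2}|\rho_u|^2\le C\|u\|^2 .
$$
Thus $\cD M$ and $M\cD$ have the same domain as $\cD$. They are skew-adjoint for the inner products $\langle\cdot,M\cdot\rangle$ and $\langle\cdot,M^{-1}\cdot\rangle$, respectively.

The operator $\cD$ reverses parity in $p$, while $G$ annihilates odd functions and has even range. The even and odd parts of $b=(\eta-\cD M)^{-1}g$ therefore satisfy $\eta b_{\rm e}=\cD b_{\rm o}$ and $\eta b_{\rm o}-\cD Mb_{\rm e}=g$. Hence $b_{\rm o}=\eta(\eta^2+\cL)^{-1}g$, which proves the identity in \eqref{eq:Sres}.

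For $s\ge1$, the function $f_s=x_3\chi(x/s)$ obeys
\begin{equation}\label{eq:fs}
\|g-\cD f_s\|^2\le Cs^{-3},\qquad\|f_s\|^2\le Cs^3 .
\end{equation}
As $\cL\ge\cD^*\cD$, this gives $S(\eta)\le C(s^{-3}+\eta^2s^3)$. For $s\le1$, the function $g_s=(1-\chi(x/s))g$ obeys $\|g-g_s\|^2\le Cs^{3/2}$ and $\|\cD g_s\|^2\le Cs^{-3/2}$. This gives $1-S(\eta)\le C(s^{3/2}+\eta^{-2}s^{-3/2})$. Optimizing in $s$ finishes the proof.
\end{proof}

We shall need to solve the resolvent equation approximately by functions that can be quantized. Given a large parameter $\Lambda$, we call a real function
$$
a(x,p)=\int k(x,u)e^{-iu\cdot p}\,du
$$
\emph{tame} if $k$ is supported in $\{\Lambda^{-1}\le|x|\le\Lambda,\ |u|\le\Lambda\}$ and each derivative of $k$ is bounded by a power of $\Lambda$. The exponents may depend on the order of the derivative, but not on $\Lambda$ or on any other parameter.

\begin{lm}\label{lm:approx}
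There is a constant $C_0$ such that, for small $\delta$, $\Lambda=\delta^{-C_0}$ and $\delta\le\eta\le\delta^{-1}$, there is a tame $a$ with
$$
\|(\eta-\cD M)\cD a-g\|\le C\delta .
$$
\end{lm}

\begin{proof}
Let $f=f_{1/\delta}$ and $a_0=(\eta-M\cD)^{-1}f$. Then $(\eta-\cD M)\cD a_0=\cD f$, which is within $C\delta$ of $g$ by \eqref{eq:fs}. It remains to regularize $a_0$.

Pairing the equation for $a_0$ with $\cD a_0$ gives $\|\cD a_0\|\le\|f\|$. We have $a_0=(\eta-\cD)^{-1}\phi$, where $\phi=f+G\cD a_0$ depends only on $x$. Since $\int\Phi(y)^{1/2}|x-y|^{-2}dy\le C$, the Cauchy-Schwarz inequality gives $\|\phi\|_\infty\le\delta^{-C}$. The operator $\eta(\eta-\cD)^{-1}$ is an average along the flow, so $|\cD a_0|=|\eta a_0-\phi|\le\delta^{-C}$. Consequently $|\rho_{\cD a_0}|\le\delta^{-C}\Phi^{1/2}$. As $\Phi^{1/2}\in L^2\cap L^4$, the $C^{0,1/4}$ norm of $\nabla\phi$ is at most $\delta^{-C}$. Let $\phi_\tau$ be a mollification of $\phi$ at a small scale $\tau$.

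Next we remove the nearly radial and the nearly circular orbits. If $\lambda^2\ge\tau$, then $c\tau\le r\le C\tau^{-1/2}$ by \eqref{eq:lambda}, and $|W''|\le C/\tau$ on this range. Divide the range into $O(\tau^{-9/2})$ intervals of length $\tau^4$. On an interval containing a point with $|W'|\le\tau^4$, the function $W$ varies by $O(\tau^7)$. The values of $\lambda^2\geq\tau$ at points where $W'^2+4q^2\le\tau^8$ therefore lie in $O(\tau^{-9/2})$ intervals of length $O(\tau^7)$. We may thus choose a smooth function $0\le\theta\le1$ of $\lambda^2$, with derivatives bounded by powers of $1/\tau$, such that
$$
\lambda^2\ge\tau\quad\text{and}\quad W'^2+4q^2\ge\tau^8\quad\text{on }\operatorname{supp}\theta,
$$
and such that $\theta=1$ outside a set of values of $\lambda^2$ of measure $O(\tau)$. At fixed $x$, these values are taken on a fraction $O((\tau/W)^{1/2})$ of the directions of $p$. Since $\int\rho W^{-1/2}<\infty$, the function $e=\cD\phi-\theta\cD\phi_\tau$ satisfies $\|e\|\le\delta^{-C}\tau^{1/4}$.

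Put $a_1=(\eta-\cD)^{-1}(\theta\phi_\tau)$. Then
$$
(\eta-\cD M)\cD(a_0-a_1)=e-\cD G(\eta-\cD)^{-1}e,
$$
and this has norm at most $\delta$ when $\tau$ is a sufficiently high power of $\delta$.

We claim that all derivatives of $a_1$ are bounded by powers of $1/\delta$. The part of $\Sigma$ where $\lambda>0$ is the product of $SO(3)$ and a region of the $(r,q)$-plane. The generators $R_1,R_2,R_3$ of rotations commute with $\cD$, and $\cD$ projects to the field $r^{-1}(2q\partial_r+W'\partial_q)$ in the plane. The field
$$
Y=(W'^2+4q^2)^{-1}(W'\partial_r-2q\partial_q)
$$
commutes with the $R_j$ and satisfies $Y\lambda^2=1$. On $\operatorname{supp}\theta$, the fields $R_j,\cD,Y$ form a frame. The frame, its inverse and their derivatives are bounded by powers of $1/\tau$. The commutator $[Y,\cD]$ annihilates $\lambda^2$, so it is a combination of $\cD$ and the $R_j$ alone. Commuting $\cD$ with a product of these fields that contains $n$ factors $Y$ thus produces only products with fewer than $n$ such factors. By Duhamel's formula and induction on $n$, every derivative of $u_t=e^{t\cD}(\theta\phi_\tau)$ is bounded by a power of $\delta^{-1}+t$. The claim follows from $a_1=\int_0^\infty e^{-\eta t}u_t\,dt$.

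Finally, extend $a_1$ to $\R^6$ by making it independent of $|p|$ and multiplying by a smooth cutoff in $p^2/\Phi$. Then truncate its Fourier transform in $p$ smoothly and evenly at $|u|\le\Lambda$. For large $C_0$ the result is tame, and the truncation changes the $C^2$ norm by at most any prescribed power of $\delta$.
\end{proof}

\section{The mean-field operator}\label{sec:mf}

From now on $N=Z$ is large and $h=N^{-1/3}$. Measuring lengths in units of $Z^{-1/3}$ turns $H_Z$ into $Z^{4/3}H$, where
$$
H=\sum_i\Big(-h^2\Delta_i-\frac1{|x_i|}\Big)+\frac1N\sum_{i<j}V(x_i-x_j).
$$
We write $E$ for the ground state energy of $H$ and keep the letter $\Psi$ for the rescaled ground state. Spin variables are suppressed and are summed over in traces and integrals. We put
$$
H_0=-h^2\Delta-\Phi,\qquad P=1(H_0\le0),\qquad P^\perp=1-P .
$$
The density of a one-particle operator $\gamma$ is $\rho_\gamma$, and
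$$
\cC(m)=\frac12\iint\frac{m(x)m(y)}{|x-y|}dx\,dy,\qquad\Ex(\gamma)=\frac12\iint\frac{|\gamma(x,y)|^2}{|x-y|}dx\,dy .
$$

\begin{thm}\label{thm:FS}
There is $0<\beta\le1/10$ such that
\begin{gather}
\cC(\rho_P-N\rho)\le Ch^{-4+\beta},\label{eq:FS}\\
|\Tr 1(H_0\le-\mu)-N|\le CNh^\beta\qquad(0\le\mu\le h).\label{eq:Weyl}
\end{gather}
\end{thm}

In the original units, \eqref{eq:FS} says that the density of the Thomas-Fermi mean-field operator differs from the Thomas-Fermi density by $O(Z^{5/3-\beta/3})$ in Coulomb energy. This is due to Fefferman and Seco \cite{FS95,FS94}, and rests on their aperiodicity theorem \cite{FS93}. The estimate \eqref{eq:Weyl} is Weyl's law with a crude remainder. Both statements are also contained in \cite{Ivrii}.

Let $\Lambda=h^{-\vartheta}$, where the small number $\vartheta>0$ will be fixed at the end, and let
$$
\Omega=\{(2\Lambda)^{-1}\le|x|\le2\Lambda\}.
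$$
\emph{We write $A\lesssim B$ if $A\le C_\vartheta\Lambda^CB$, with an exponent $C$ that does not depend on $\vartheta$.} In particular $\log(1/h)\lesssim1$ and $|\Omega|\lesssim1$. Estimates written with an explicit constant $C$ contain no hidden powers of $\Lambda$.

\begin{lm}\label{lm:local}
For $x,y\in\Omega$ and $|\mu|\le2$,
\begin{gather}
1(|H_0-\mu|\le h)(x,x)\lesssim h^{-2},\label{eq:ldos}\\
\Big|P(x,y)-(2\pi h)^{-3}\int_{p^2<\Phi(y)}e^{ip\cdot(x-y)/h}dp\Big|\lesssim h^{-5/2}.\label{eq:kernel}
\end{gather}
\end{lm}

\begin{proof}
The first bound is a standard quasimode estimate, and we obtain it from Morawetz's identity \cite{Mor}. Let $u$ be a unit vector in the range of the projection in \eqref{eq:ldos}. Let $v$ be $u$ multiplied by a smooth cutoff to a ball of radius $(8\Lambda)^{-1}$ around $x$. Local ellipticity gives $\|\nabla v\|\lesssim h^{-1}$ and $\|(H_0-\mu)v\|\lesssim h$. In polar coordinates centered at $x$, put $v'=(\partial_r+r^{-1})v$. Then $\|v'\|\lesssim h^{-1}$ by Hardy's inequality, and $2\Rea\langle-\Delta v,v'\rangle\ge4\pi|v(x)|^2$. Therefore
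$$
4\pi h^2|u(x)|^2\le2\Rea\langle(H_0-\mu)v,v'\rangle-\int(\partial_r\Phi)|v|^2\lesssim1,
$$
which is \eqref{eq:ldos}.

For \eqref{eq:kernel} we compare $H_0$ with $H_y=-h^2\Delta-\Phi(y)$. Both spectra lie in $[-h^{-2}/4,\infty)$. Let $\varepsilon=h^{1/2}$, and let $\Gamma$ consist of the segments $\pm i[\varepsilon,h^{-2}]$ and the left half of the circle $|z|=h^{-2}$. In Cauchy's formula for $1(t\le0)$, the missing segment $[-i\varepsilon,i\varepsilon]$ contributes $-\pi^{-1}\arctan(\varepsilon/t)$. This differs from $-\pi^{-1}\varepsilon t/(t^2+\varepsilon^2)$ by $O(\varepsilon^2/(t^2+\varepsilon^2))$. On the two spectra we thus have
\begin{equation}\label{eq:contour}
1(t\le0)=\int\frac{dm(z)}{t-z}+O\Big(\frac{\varepsilon^2}{t^2+\varepsilon^2}\Big),
\end{equation}
where $m$ is a multiple of $dz$ on $\Gamma$ plus point masses of size $O(\varepsilon)$ at $\pm i\varepsilon$.

For $z\in\Gamma$, the function $e_y=(H_y-z)^{-1}\delta_y$ equals $e^{i\zeta|x-y|/h}/(4\pi h^2|x-y|)$, where $\zeta^2=\Phi(y)+z$ and $s=\operatorname{Im}\zeta\gtrsim\min\{|z|,|z|^{1/2}\}$. The function $U=\Phi-\Phi(y)$ obeys $|U(x)|\lesssim|x-y|(1+|x|^{-1})$. Hence
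$$
\|e_y\|^2\lesssim h^{-3}s^{-1},\qquad\|Ue_y\|^2\lesssim h^{-1}s^{-3}.
$$
The resolvent identity $(H_0-z)^{-1}\delta_y=e_y+(H_0-z)^{-1}Ue_y$ and $|z|\ge h^{1/2}$ first show that $\|(H_0-z)^{-1}\delta_y\|^2\lesssim h^{-3}s^{-1}$. Using this bound at $x$, the same identity shows that the two resolvent kernels differ at $(x,y)$ by $\lesssim h^{-2}\max\{|z|^{-2},|z|^{-1}\}$. Integration against $m$ gives $\lesssim h^{-2}\varepsilon^{-1}$. By the Cauchy-Schwarz inequality and the resolvent bounds at $z=i\varepsilon$, the remainder in \eqref{eq:contour} contributes $\lesssim\varepsilon h^{-3}$ to either kernel.
\end{proof}

\section{The energy excess}\label{sec:excess}

We write $\dG(T)=\sum_iT_i$. The excess energy relative to the Fermi sea is
$$
\mathbb H=\dG(H_0)-\Tr H_0P\ge0,
$$
and our set of low-lying states is
$$
\cE=\{\psi:\|\psi\|\le1,\ \langle\psi,(H-E)\psi\rangle\le1\}.
$$
Let $\gamma$ be either $P$ or the one-particle density matrix of a normalized $\psi\in\cE$. In both cases $\Tr(-h^2\Delta-|x|^{-1})\gamma\le1$ and $\Tr\gamma\le2N$. The Lieb-Thirring inequality then gives
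\begin{equation}\label{eq:LT}
\Tr(-h^2\Delta\gamma)+\|\rho_\gamma\|_{5/3}+\int\frac{\rho_\gamma}{|x|}\le CN .
\end{equation}

The following upper bound is known in substance \cite{FS94,Ivrii}. We derive it in the form we need, with exactly $N$ electrons.

\begin{lm}\label{lm:upper}
We have $E\le\Tr H_0P-N\cC(\rho)-N^{-1}\Ex(P)+Ch^{-1+\beta/2}$.
\end{lm}

\begin{proof}
Put $s=c_0h^{-(2+\beta)/7}$, $\chi_s=\chi(\cdot/s)$, $\bar\chi_s=(1-\chi_s^2)^{1/2}$ and $\gamma=\chi_sP\chi_s$. By \eqref{eq:FS},
\begin{equation}\label{eq:dual}
\Big|\int(\rho_P-N\rho)u\Big|\le Ch^{-2+\beta/2}\|\nabla u\|_2
\end{equation}
for $u$ vanishing at infinity. Taking $u=\chi_s^2$ gives $\Tr\gamma\le N-cNs^{-3}+Ch^{-2+\beta/2}s^{1/2}\le N$ if $c_0$ is small. Lieb's variational principle \cite{LiebVP}, and the monotonicity of the energy in the number of electrons, yield
$$
E\le\Tr H_0\gamma-N\cC(\rho)+N^{-1}\cC(\rho_\gamma-N\rho)-N^{-1}\Ex(\gamma).
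$$
By the IMS formula and \eqref{eq:dual},
\begin{align*}
\Tr H_0(\gamma-P)&\le\int\big(\Phi\bar\chi_s^2+h^2|\nabla\chi_s|^2+h^2|\nabla\bar\chi_s|^2\big)\rho_P\\
&\le C(Ns^{-7}+h^{-2+\beta/2}s^{-7/2})\le Ch^{-1+\beta}.
\end{align*}
Multiplication by $\chi_s^2$ is uniformly bounded in the Coulomb norm, so $\cC(\rho_\gamma-N\rho)\le C(h^{-4+\beta}+N^2s^{-7})\le Ch^{-4+\beta}$. Finally, \eqref{eq:Weyl} and \eqref{eq:dual} give $\int\bar\chi_s^2\rho_P\le CNh^\beta$. Hardy's inequality in $y$ and \eqref{eq:LT} then give
$$
\Ex(P)-\Ex(\gamma)\le\iint\frac{\bar\chi_s(x)^2|P(x,y)|^2}{|x-y|}\le C(Nh^\beta)^{1/2}(h^{-2}N)^{1/2}.\qedhere
$$
\end{proof}

For the lower bound we use the Fefferman-de la Llave formula \cite{FL}. With the \emph{cells} $X=\chi((\cdot-z)/r)$ and a suitable constant $c_\chi$,
$$
V(x-y)=\int X(x)X(y)\dm,\qquad d\mathfrak m=c_\chi r^{-5}\,dr\,dz .
$$
Put $\cN_X=\dG(X)$ and $n_X=N\int X\rho$. Then
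\begin{equation}\label{eq:identity}
H=\dG(H_0)-N\cC(\rho)+\frac1{2N}\int\big[(\cN_X-n_X)^2-\dG(X^2)\big]\dm .
\end{equation}
We denote annihilation operators by $\sa(u)$ and $\sa_x$, and we split $\sa_x=\scc_x+\sd_x$, where $\scc_x=\sa(P^\perp\delta_x)$ and $\sd_x=\sa(P\delta_x)$.

\begin{lm}\label{lm:excess}
Let $\alpha=\beta/8$. For all $\psi\in\cE$,
$$
\langle\psi,\mathbb H\psi\rangle+\frac1N\int_{r>h^{1/2}}\|(\cN_X-n_X)\psi\|^2\dm\le Ch^{-1+\alpha}.
$$
\end{lm}

\begin{proof}
The left side is a non-negative quadratic form, and $\psi=(\psi+2\Psi)-2\Psi$. We may therefore assume $\|\psi\|=1$. Let $\gamma$ be the density matrix of $\psi$, and let $w_X$ be the expectation of the bracket in \eqref{eq:identity}. Lemma~\ref{lm:upper} gives
\begin{equation}\label{eq:start}
\langle\mathbb H\rangle+\frac1{2N}\int w_X\dm+\frac1N\Ex(P)\le Ch^{-1+\beta/2}.
\end{equation}
We have $w_X\ge-\langle\cN_X\rangle\min\{1,2n_X\}$, and $n_X\le CNr^3|x|^{-3/2}$ for every $x\in\operatorname{supp}X$. Using $\min\{1,t\}\le t^{1/2}$ and \eqref{eq:LT}, we obtain for any $r_1,r_2>0$
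\begin{equation}\label{eq:ends}
\frac1N\int_{r<r_1}w_X\dm\ge-C(Nr_1)^{1/2},\qquad\frac1N\int_{r>r_2}\dG(X^2)\dm=\frac C{r_2}.
\end{equation}
The choice $r_1=r_2=h$ shows that $\langle\mathbb H\rangle\le Ch^{-1}$.

We now argue as in \cite{BFHS}. The non-negative operator $\Theta=P^\perp\gamma P^\perp+P(1-\gamma)P$ counts particles and holes, and $\langle\mathbb H\rangle=\Tr|H_0|\Theta$. Lowering the chemical potential by $h$ and using \eqref{eq:Weyl}, we bound the number of holes by
$$
\Tr P(1-\gamma)\le h^{-1}\langle\mathbb H\rangle+\Tr1(-h<H_0\le0)\le CNh^\beta .
$$
The sum rule $\Tr\gamma=N$ gives $\Tr P^\perp\gamma=N-\Tr P+\Tr P(1-\gamma)$. Hence
\begin{equation}\label{eq:Theta}
\Tr\Theta\le CNh^\beta .
\end{equation}
We also note that $(\gamma-P)^2\le\Theta$, because $\gamma^2\le\gamma$.

For cells of intermediate size we use a variant of the correlation inequalities of Bach \cite{Bach} and of Graf and Solovej \cite{GS}. Let $1_X$ be the indicator function of $\operatorname{supp}X$, and put
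$$
m_X=\Tr1_XP,\qquad e_X=\Tr1_X\Theta,\qquad v_X=\|P^\perp XP\|_2^2\le m_X .
$$
Let $B=\dG(PXP^\perp)=\int X(x)\sd_x^*\scc_x\,dx$ and $\mathcal S=B^*-B=\dG([X,P])$. Expanding $\|(\cN_X-n_X-\mathcal S)\psi\|^2\ge0$ gives
$$
\|(\cN_X-n_X)\psi\|^2\ge\Tr\gamma[X,[X,P]]-\|\mathcal S\psi\|^2 .
$$
Here $\Tr P[X,[X,P]]=2v_X$, and replacing $P$ by $\gamma$ in the first factor costs at most $C(e_Xv_X)^{1/2}$. Moreover $\|B\psi\|^2\le m_Xe_X$, and $[B,B^*]\le v_X$ implies $\|\mathcal S\psi\|\le v_X^{1/2}+2\|B\psi\|$. It follows that
$$
\|(\cN_X-n_X)\psi\|^2\ge v_X-C(m_Xe_X)^{1/2}-Cm_X\min\{1,e_X\}^{1/2},
$$
the case $e_X>1$ being trivial. Now $v_X=\Tr X^2P-\Tr XPXP$, and the $z$-integral of $\Tr X^2(\gamma-P)$ is $Cr^3(N-\Tr P)$. We integrate the two error terms by H\"older's inequality, with exponents $(2,2)$ and $(5/3,5/2)$. By \eqref{eq:Weyl}, \eqref{eq:LT} and \eqref{eq:Theta},
$$
\int(w_X+\Tr XPXP)\,dz\ge-CNr^3\big(h^{\beta/2}+(r^3Nh^\beta)^{2/5}\big).
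$$
Use this for $r_1=h^{1+\beta/4}<r<r_2=h^{1-\beta/4}$, and \eqref{eq:ends} for the other cells. The terms $\Tr XPXP$ are compensated by $\Ex(P)=\frac12\int\Tr XPXP\dm$ in \eqref{eq:start}. The remaining errors are bounded by a constant times
$$
(Nr_1)^{1/2}+r_2^{-1}+h^{\beta/2}r_1^{-1}+r_2^{1/5}(Nh^\beta)^{2/5}\le Ch^{-1+\beta/8}.\qedhere
$$
\end{proof}

\section{The equation of motion}\label{sec:motion}

Throughout this section $\xi,\psi\in\cE$. The use of particle-hole operators, and their control by the excess kinetic energy, is familiar from work on the homogeneous Fermi gas \cite{HPR,BNPSS21,CHN}. Here momentum space is replaced by the spectrum of $H_0$.

Divide $\R$ into \emph{windows} $I$ by the points $0$ and $\pm2^jh$, where $j\ge0$ and $2^jh<2$. The point $0$ is assigned to the negative side. There are $\lesssim1$ windows. The two adjacent to $0$ are called \emph{inner}, and the one that is unbounded above is called the \emph{top} window. Put $\Pi_I=1_I(H_0)$ and $\varepsilon_I=\max\{h,\operatorname{dist}(I,0)\}$. We define $\sbb_I(u)=\sa(\Pi_Iu)$ for positive windows and $\sbb_I(u)=\sa(\Pi_Iu)^*$ for negative windows, and $\sbb_I(x)=\sbb_I(\delta_x)$. Thus
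$$
\scc_x=\sum_{I>0}\sbb_I(x),\qquad \sd_x^*=\sum_{I<0}\sbb_I(x).
$$
Lemma~\ref{lm:local} shows that for $x\in\Omega$
\begin{equation}\label{eq:bnorm}
\|\sbb_I(x)\|^2=\Pi_I(x,x)\lesssim\varepsilon_IN\qquad\text{unless $I$ is the top window.}
\end{equation}
Since $\mathbb H\ge\sum_I\operatorname{dist}(I,0)\int\sbb_I(x)^*\sbb_I(x)\,dx$, Lemma~\ref{lm:excess} and \eqref{eq:bnorm} give
\begin{equation}\label{eq:bcount}
\varepsilon_I\int_\Omega\|\sbb_I(x)\psi\|^2dx\lesssim
\begin{cases}h^{-1}&\text{if $I$ is inner},\\ h^{-1+\alpha}&\text{otherwise.}\end{cases}
\end{equation}

We identify a tame function $a$ with its Weyl quantization, whose kernel is
$$
a(x,x')=h^{-3}k\Big(\frac{x+x'}2,\frac{x-x'}h\Big).
$$
Fix such an $a$. Put $A=\dG(a)$ and $T_U=\frac ih[U,a]$ for real functions $U(x)$. A partition of unity in $x$ at scale $h$ gives $a=\sum_ma_m$, with $m\in h\mathbb Z^3$. The kernel of $a_m$ is supported in $Q_m\times Q_m$, where $Q_m\subset\Omega$ is a cube of side $C\Lambda h$ centered at $m$. There are $\lesssim N$ cubes, and each meets $\lesssim1$ others. Define
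$$
w_m=h^{-5/2}\inf_{t\in\R}\|U-t\|_{L^2(Q_m)},\qquad\kappa_m(\psi)^2=\sum_I\varepsilon_I\int_{Q_m}\|\sbb_I(x)\psi\|^2dx .
$$
By \eqref{eq:bcount},
\begin{equation}\label{eq:kappa}
\sum_m\kappa_m(\psi)^2\lesssim h^{-1}.
\end{equation}
For a bounded self-adjoint $T$ we write
$$
\dG(T)-\Tr TP=B+B^*+B^0,\qquad B=\dG(PTP^\perp).
$$
Then $B$ is a sum of terms $\sbb\sbb$, and $B^0$ is a sum of terms $\pm\sbb^*\sbb$.

\begin{lm}\label{lm:onebody}
If $T=1_\Omega T1_\Omega$, then
\begin{equation}\label{eq:crude}
|\langle\xi,(\dG(T)-\Tr TP)\psi\rangle|\lesssim h^{-2}\|T\| .
\end{equation}
If $T=T_U$, then $\|T\|_1\lesssim\sum w_m$, $\|T\|_2^2\lesssim\sum w_m^2$, and
\begin{gather}
\|B\psi\|\lesssim\sum w_m\kappa_m(\psi),\qquad\|B^*\psi\|\le\|T\|_2+\|B\psi\|,\label{eq:B}\\
|\langle\xi,B^0\psi\rangle|\lesssim\sum w_m\big(\kappa_m(\xi)+\kappa_m(\psi)\big),\label{eq:B0weak}\\
\|B^0\psi\|^2\lesssim\Big(\sum w_m\Big)\sum w_m\kappa_m(\psi)^2+h^{-1}\sum w_m^2\kappa_m(\psi)^2.\label{eq:B0}
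\end{gather}
\end{lm}

\begin{proof}
It suffices to treat one pair of windows $I,I'$ at a time. Write $\|\sbb_I\psi\|_\Omega^2$ for the integral in \eqref{eq:bcount}. In \eqref{eq:crude}, a term of $B^0$ contributes at most $\|T\|\|\sbb_I\xi\|_\Omega\|\sbb_{I'}\psi\|_\Omega\lesssim h^{-2}\|T\|$. In a term of $B$ we may assume that $\varepsilon_{I'}\le\varepsilon_I$ and that $I'$ is not the top window. By the Cauchy-Schwarz inequality and \eqref{eq:bnorm}, its norm on $\psi$ is at most
$$
\|T\Pi_{I'}\|_2\|\sbb_I\psi\|_\Omega\lesssim\|T\|(\varepsilon_{I'}N)^{1/2}(h\varepsilon_I)^{-1/2}\le h^{-2}\|T\|.
$$
Moving $B^*$ to the other side, we obtain \eqref{eq:crude}.

Expanding the kernel of $a_m$ in a Fourier series writes $a_m$ as a sum of rank one operators. The coefficients have absolute sum $\lesssim1$, and the functions involved are bounded by $h^{-3/2}1_{Q_m}$. Consequently
$$
\tfrac ih[U,a_m]=\sum_js_j|u_j\rangle\langle u_j'|,\qquad s_j\ge0,\qquad\sum_js_j\lesssim w_m,
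$$
with unit vectors $u_j,u_j'\in L^2(Q_m)$. The bounds on $\|T\|_1$ and $\|T\|_2$ follow. For a unit vector $u\in L^2(Q_m)$ and \emph{every} window,
$$
\|\sbb_I(u)\|^2\lesssim\varepsilon_I,\qquad\varepsilon_I\|\sbb_I(u)\psi\|^2\le\kappa_m(\psi)^2 .
$$
The first bound follows from \eqref{eq:bnorm} and is trivial for the top window. In a product of two such operators we use the norm bound on the one with the smaller $\varepsilon_I$. This gives \eqref{eq:B0weak}, and also
\begin{equation}\label{eq:pair}
\|\sbb_I(u)\sbb_{I'}(u')\psi\|\lesssim\kappa_m(\psi)+\kappa_{m'}(\psi)
\end{equation}
for unit vectors $u\in L^2(Q_m)$, $u'\in L^2(Q_{m'})$. Together with $[B,B^*]\le\|T\|_2^2$, this proves \eqref{eq:B}.

Finally let $j$ run over the terms of all cubes, and consider $\sum_js_j\sbb_I(u_j)^*\sbb_{I'}(u_j')$ with $I,I'>0$. By the anticommutation relations, its squared norm on $\psi$ is
$$
\Big\|\sum_js_j\Pi_Iu_j\otimes\sbb_{I'}(u'_j)\psi\Big\|^2-\sum_{j,l}s_js_l\big\langle\sbb_I(u_l)\sbb_{I'}(u_j')\psi,\sbb_I(u_j)\sbb_{I'}(u_l')\psi\big\rangle .
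$$
By \eqref{eq:pair}, the second term is bounded by the first term of \eqref{eq:B0}. In the first term we drop $\Pi_I$ and use the bounded overlap of the cubes and $\varepsilon_{I'}\ge h$. This gives the second term of \eqref{eq:B0}. Negative windows are treated in the same way.
\end{proof}

The field induced by $a$ has a quantum and a classical version,
$$
\phi_h(y)=N^{-1}\Tr T_{V(\cdot-y)}P,\qquad\phi_a=G\cD a=V*\rho_{\cD a}.
$$
Both are regarded as functions on $\R^3$. All derivatives of $\phi_a$ are bounded by powers of $\Lambda$.

\begin{lm}\label{lm:semi}
We have
$$
\Big|N^{-1}\langle\Psi,A\Psi\rangle-\int a\ftf\Big|\lesssim h^{1/2},\qquad\|\nabla(\phi_h-\phi_a)\|_\infty\lesssim h^{1/2}.
$$
The density $\rho_\Psi$ of $\Psi$ obeys $\|N^{-1}\rho_\Psi-\rho\|_1\le Ch^{c}$, with $c>0$ independent of $\vartheta$.
\end{lm}

\begin{proof}
The first estimate follows from \eqref{eq:crude} and \eqref{eq:kernel}. Next,
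$$
\phi_h(y)=\frac i{hN}\iint\big(V(x-y)-V(x'-y)\big)a(x,x')P(x',x)\,dx\,dx' .
$$
By \eqref{eq:kernel} we may replace $P$ by the Fermi gas kernel with $\Phi$ evaluated at $(x+x')/2$, at the cost of an error $\lesssim h^{-5/2}$ in the kernel. For $|u|\le\Lambda h$ we have $\int_\Omega|\nabla V(x-y)-\nabla V(x+u-y)|dx\lesssim h$. The replacement therefore changes $\nabla\phi_h$ by $\lesssim h^{1/2}$. What remains is the Coulomb potential of the density
$$
\frac ih\int\big[\tilde k(x-\tfrac{hu}2,u)-\tilde k(x+\tfrac{hu}2,u)\big]du,\qquad\tilde k(x,u)=k(x,u)\int\ftf e^{-iu\cdot p}dp .
$$
This density is supported in $\Omega$. Up to an error $\lesssim h$ it equals $\operatorname{div}_x\int\ftf\nabla_pa\,dp$, which is $\rho_{\cD a}$ by \eqref{eq:bracket}.

Finally, \eqref{eq:crude} for multiplication operators and \eqref{eq:kernel} give $\int_\Omega|N^{-1}\rho_\Psi-\rho|\lesssim h^{1/2}$. Both densities have total mass one and $\int_{\Omega^c}\rho\le C\Lambda^{-3/2}$. Applying this with one fixed small value of $\vartheta$ gives the last claim.
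\end{proof}

The next lemma is the main step. In our units, a single excitation created by $A$ has amplitude of order $h^{-1}$.

\begin{lm}\label{lm:motion}
There is a constant $t_h$ such that
$$
\frac ih[H,A]=\dG(\cD a+\phi_h)+t_h+\cR,\qquad|\langle\xi,\cR\psi\rangle|\lesssim h^{-1+\alpha/8}\quad\text{for all }\xi,\psi\in\cE .
$$
\end{lm}

\begin{proof}
We call an operator \emph{negligible} if it obeys the stated bound after subtraction of a constant. By Taylor's formula, $\frac ih[H_0,a]-\cD a$ is an operator on $L^2(\Omega)$ of norm $\lesssim h^2$. Its contribution is negligible by \eqref{eq:crude}.

Put $r_0=h^{\alpha/8}$ and split $V=v+v'$, where $v(x-y)=\int_{r<r_0}X(x)X(y)\dm$. Split $\phi_h$ accordingly. Since $-h^2\Delta-|x|^{-1}=H_0-V*\rho$, it remains to show that
\begin{equation}\label{eq:goal}
\frac i{hN}\Big[\sum_{j<l}v(x_j-x_l),A\Big]-\dG(T_{v*\rho})-\dG\big(N^{-1}\Tr T_{v(\cdot-y)}P\big)
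\end{equation}
is negligible, and that the same holds with $v'$ in place of $v$. The last operator is the second quantization of a function of $y$.

\emph{Long distances.} For $v'$, the expression \eqref{eq:goal} equals a constant plus
$$
\frac1N\int_{r>r_0}\big[(\dG(T_X)-\Tr T_XP)(\cN_X-n_X)-\dG(T_XX)\big]\dm .
$$
For $U=X$ we have $w_m\lesssim r^{-1}$. Lemma~\ref{lm:onebody} and \eqref{eq:kappa} give $\|(\dG(T_X)-\Tr T_XP)\xi\|^2\lesssim r^{-2}h^{-4}$. Only cells meeting $\Omega$ contribute, and their centers fill a volume $\lesssim(1+r)^3$. By the Cauchy-Schwarz inequality and Lemma~\ref{lm:excess}, the matrix element of the first term is
$$
\lesssim(h^{-1}r_0^{-6})^{1/2}(h^{-1+\alpha})^{1/2}=h^{-1+\alpha/8}.
$$
The second term has norm $\lesssim r_0^{-5}$, because $\|T_X\|\lesssim r^{-1}$.

\emph{Short distances.} The function $v$ is supported in $|x|\le4r_0$ and satisfies $|\nabla v|\le C|x|^{-2}$, $0\le v\le V$ and $0\le\hat v\le\hat V$. Put $T_y=T_{v(\cdot-y)}$, which vanishes for $y\notin\Omega$, and
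$$
F_y=N^{-1}(\dG(T_y)-\Tr T_yP)=B_y+B_y^*+B_y^0 .
$$
The three terms now include the factor $N^{-1}$. The weights for $T_y$ satisfy $w_m\lesssim(|m-y|+h)^{-2}$ and vanish for $|m-y|>5r_0$. Thus
$$
\sum_mw_m\lesssim Nr_0,\quad\sum_mw_m^2\lesssim h^{-4},\quad\int w_m\,dy\lesssim r_0,\quad\int w_m^2\,dy\lesssim h^{-1}.
$$
Lemma~\ref{lm:onebody} and \eqref{eq:kappa} therefore give
\begin{gather}
\|F_y\|\lesssim r_0,\qquad N^{-1}\|T_y\|\lesssim h,\qquad\int\|F_y\psi\|^2dy\lesssim h^2,\label{eq:F}\\
\int\big(\|B_y\psi\|^2+\|B_y^0\psi\|^2\big)dy\lesssim r_0^2h^2 .\label{eq:Fsmall}
\end{gather}

The expression \eqref{eq:goal} equals $\int\sa_y^*F_y\sa_y\,dy-\dG(T_{v*\rho})$. Insert $\sa_y=\scc_y+\sd_y$ and use $[\dG(T),\sa(u)^*]=\sa(Tu)^*$ and its adjoint. Up to a constant, the result is
$$
\dG(T_U)-\dG(T^{\rm ex})+\mathcal Q .
$$
Here $U=v*(N^{-1}\rho_P-\rho)$, the operator $T^{\rm ex}$ is the sum of the operator with kernel $N^{-1}(T_yP\delta_y)(x)$ and its adjoint, and
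$$
\mathcal Q=\int\big(\scc_y^*F_y\scc_y-\sd_yF_y\sd_y^*+\scc_y^*\sd_yF_y+F_y\sd_y^*\scc_y\big)dy .
$$
We show that each of the three terms is negligible.

\emph{The direct term.} By \eqref{eq:FS}, $\|\nabla U\|_2^2\le Ch^{2+\beta}$. By Poincar\'e's inequality the weights for this $U$ satisfy $\sum w_m^2\lesssim h^{-1+\beta}$. Hence \eqref{eq:kappa}, \eqref{eq:B} and \eqref{eq:B0weak} give the bound $h^{-1+\beta/2}$.

\emph{The exchange term.} Substituting $x'\mapsto x+y-x'$ in the adjoint part, we find
\begin{multline*}
T^{\rm ex}(x,y)=\frac i{hN}\int\big(v(x-y)-v(x'-y)\big)\\
\times\big[a(x,x')P(x',y)-a(x+y-x',y)P(x,x+y-x')\big]dx' .
\end{multline*}
Only $|x'-x|\le\Lambda h$ contributes, and the average of $h^{-1}|v(x-y)-v(x'-y)|$ over this ball is $\lesssim|x-y|^{-2}$. The square bracket would vanish for translation invariant $a$ and $P$.

Let $R=h^{2/3}$. For $|x-y|\le R$, the regularity of $k$ and \eqref{eq:kernel} bound the bracket by $h^{-3}h^{-5/2}$. Hence $|T^{\rm ex}(x,y)|\lesssim h^{1/2}|x-y|^{-2}$ there, and the $y$-integral over this region is $\lesssim h^{1/2}R$. For $|x-y|>R$ we use $\int|P(x',y)|^2dy=P(x',x')\lesssim N$ and the Cauchy-Schwarz inequality. The $y$-integral is then $\lesssim N^{-1/2}R^{-1/2}$. Schur's test gives $\|T^{\rm ex}\|\lesssim h^{7/6}$, and \eqref{eq:crude} shows that the term is negligible.

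\emph{The quartic term.} Expand $\scc_y$ and $\sd_y$ in windows. This produces terms $\sbb_I^*F_y\sbb_{I'}$, $\sbb_I^*\sbb_{I'}^*F_y$ and their adjoints, with both operators $\sbb$ evaluated at $y$. If $I$ and $I'$ are both the top window, then \eqref{eq:bcount} and $\|F_y\|\lesssim r_0$ give the bound $h^{-1+\alpha}$.

Suppose next that the windows are neither both top nor both inner. By symmetry, we may assume that $\varepsilon_{I'}\le\varepsilon_I$, that $I$ is not inner, and that $I'$ is not the top window. We let $\sbb_I$ act on $\xi$. By \eqref{eq:bnorm} and \eqref{eq:F},
$$
\|\sbb_{I'}^*F_y\psi\|+\|F_y\sbb_{I'}\psi\|\lesssim(\varepsilon_{I'}N)^{1/2}(\|F_y\psi\|+h),
$$
where we used $\|[F_y,\sbb_{I'}]\|\le N^{-1}\|T_y\|\|\sbb_{I'}\|$. By \eqref{eq:bcount}, the matrix element is $\lesssim(Nh^{-1+\alpha})^{1/2}h=h^{-1+\alpha/2}$.

Finally let both windows be inner. Then $\|\sbb_I(y)\|\lesssim h^{-1}$, and $|\Pi_I(x,y)|\lesssim h^{-2}$ on $\Omega\times\Omega$. Therefore
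$$
\|T_y\Pi_I\delta_y\|^2\lesssim\sum_mw_m^2\|\Pi_I\delta_y\|_{L^2(Q_m)}^2\lesssim h^{-5}.
$$
The commutator of $\sbb_I$ or $\sbb_I^*$ with any of $B_y,B_y^*,B_y^0$ thus has norm $\lesssim N^{-1}h^{-5/2}=h^{1/2}$. At a total cost $\lesssim h^{-1/2}$, we may move $B_y^*$ to the far left and $B_y,B_y^0$ to the far right. By \eqref{eq:Fsmall}, what is left is
$$
\lesssim h^{-2}\int_\Omega\big(\|B_y\xi\|+\|B_y\psi\|+\|B_y^0\psi\|\big)dy\lesssim r_0h^{-1}=h^{-1+\alpha/8}.\qedhere
$$
\end{proof}

\section{Oscillator strengths}\label{sec:osc}

Let $K=(H-E)/h$, which is the rescaled form of $(H_Z-E_Z)/Z$. We consider observables $u=a+\phi$, where $a$ is tame and $\phi(x)$ is a real function whose derivatives of positive order are bounded by powers of $\Lambda$. Put
$$
Ju=hK^{1/2}\dG(u)\Psi .
$$
This is well defined since $\Psi$ decays exponentially. The measure $\nu_Z$ is the spectral measure of $K$ in the vector $Jx_3$, so that
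\begin{equation}\label{eq:SZ}
S_Z(\eta)=\eta\Rea\langle Jx_3,(\eta-iK)^{-1}Jx_3\rangle .
\end{equation}

\begin{lm}\label{lm:isometry}
There is $c>0$, independent of $\vartheta$, such that for any two such observables
$$
\big|\Rea\langle Ju,Ju'\rangle-\tfrac12\langle\cD u,M\cD u'\rangle\big|\lesssim h^c .
$$
\end{lm}

\begin{proof}
By polarization we may take $u=u'=a+\phi$. The sum rule gives $\|J\phi\|^2=N^{-1}\int\rho_\Psi|\nabla\phi|^2$. Since $G\cD\phi=0$, this term is handled by Lemma~\ref{lm:semi} and \eqref{eq:bracket}. The other terms are
\begin{align*}
\Rea\langle J\phi,Ja\rangle&=-\tfrac12h^2\langle\Psi,i[A,\dG(2p\cdot\nabla\phi)]\Psi\rangle,\\
\|Ja\|^2&=-\tfrac12h^2\langle\Psi,i[A,\dot A]\Psi\rangle,\qquad\dot A=\tfrac ih[H,A].
\end{align*}
For $b=2p\cdot\nabla\phi$ and for $b=\cD a+\phi_a$, Taylor's formula shows that $\frac ih[a,b]$ differs from the quantization of $\{a,b\}$ by $\lesssim h$ in norm. Also $\|T_{\phi_h-\phi_a}\|\lesssim h^{1/2}$. By Lemma~\ref{lm:semi} and \eqref{eq:bracket}, each such $b$ contributes $\frac12\langle b,\cD a\rangle$, up to an error $\lesssim h^{1/2}$. These are the required main terms. In view of Lemma~\ref{lm:motion}, it remains to show that
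\begin{equation}\label{eq:AR}
|\langle\Psi,[A,\cR]\Psi\rangle|\lesssim h^{-2+\alpha/16}.
\end{equation}

We first claim that the first two derivatives in $s$ of $e^{isA}\dot Ae^{-isA}$ and of $e^{isA}\cR e^{-isA}$ have norm $\lesssim N$. This is clear for the one-body parts. The two-body part of either operator is
$$
\frac1N\sum_le^{isa_l}\Big[\sum_{j\ne l}\big(e^{isa}T_{V(\cdot-x_l)}e^{-isa}\big)_j\Big]e^{-isa_l},
$$
where the indices indicate the electron on which an operator acts. For fixed $l$, the bracket acts on functions that are antisymmetric in the other variables. Its norm is thus at most $\sup_y\|T_{V(\cdot-y)}\|_1\lesssim N$. Each derivative costs at most a factor $C\|a\|$, which proves the claim.

Let $\psi_s=e^{-isA}\Psi$ and $e(s)=\langle\psi_s,(H-E)\psi_s\rangle$. Then $e(0)=e'(0)=0$ and $e'(s)=-h\langle\psi_s,\dot A\psi_s\rangle$, so $e(s)\lesssim hNs^2$. For $s=h^{1+\alpha/16}$ we conclude that $\psi_s\in\cE$. Taylor's formula for $\langle\psi_s,\cR\psi_s\rangle$ and Lemma~\ref{lm:motion} now bound the left side of \eqref{eq:AR} by
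$$
\lesssim s^{-1}h^{-1+\alpha/8}+Ns\lesssim h^{-2+\alpha/16}.\qedhere
$$
\end{proof}

We can now prove \eqref{eq:mainS}. Put $\delta=\Lambda^{-1/C_0}$ and let $\delta\le\eta\le\delta^{-1}$. Take $a$ from Lemma~\ref{lm:approx} and set $u=\eta a-\cD a-\phi_a$. Then $\cD u=(\eta-\cD M)\cD a$ on $\Sigma$, so $\|\cD(u-x_3)\|\le C\delta$. Since $\dot A\Psi=iKA\Psi$, Lemma~\ref{lm:motion} gives
$$
(\eta-iK)A\Psi=\dG(u)\Psi-\dG(\phi_h-\phi_a)\Psi-t_h\Psi-\cR\Psi .
$$
Apply $hK^{1/2}(\eta-iK)^{-1}$, which annihilates $\Psi$. The sum rule and Lemma~\ref{lm:semi} give $\|J(\phi_h-\phi_a)\|\lesssim h^{1/2}$. For a unit vector $\xi$, the vector $K^{1/2}(\eta+iK)^{-1}\xi$ is a multiple $\lesssim1$ of an element of $\cE$. Hence
$$
\|(\eta-iK)^{-1}Ju-Ja\|\lesssim h^{\alpha/8}.
$$
Now fix $\vartheta$ so small that all errors of the form $\lesssim h^c$ above are $O(\delta^2)$. Lemma~\ref{lm:isometry} gives $\|J(u-x_3)\|\le C\delta$. By \eqref{eq:SZ} and Lemma~\ref{lm:isometry} again,
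$$
S_Z(\eta)=\eta\Rea\langle Jx_3,Ja\rangle+O(\delta)=\frac\eta2\langle g,\cD a\rangle+O(\delta).
$$
On the other hand $\|\cD a-(\eta-\cD M)^{-1}g\|\le C\delta/\eta$, so \eqref{eq:Sres} shows that $|S_Z(\eta)-S(\eta)|\le C\delta$. Both functions are increasing with values in $[0,1]$, and $S(\delta)+1-S(\delta^{-1})\le C\delta$. The estimate therefore extends to all $\eta>0$. Since $\delta$ is a fixed negative power of $Z$, this is \eqref{eq:mainS}. Weak convergence follows, because $\eta^{-2}S_Z(\eta)$ is the Stieltjes transform of the distribution of $\omega^2$.

To control the logarithm we also need to exclude extremely small and extremely large frequencies. For this we return to the original units. A uniform lower bound on the ionization energy is given in \cite{OAI}. A polynomial bound is enough for us, and it follows from a quantitative form of Zhislin's argument \cite{Zh}.

\begin{lm}\label{lm:moments}
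For $Z\ge2$ we have $\int(\omega+\omega^{-1})\,d\nu_Z\le Z^C$.
\end{lm}

\begin{proof}
We have $(H_Z-E_Z)\mathfrak d\Psi=-2\sum_i\partial_{i,3}\Psi$, so the kinetic energy bound \eqref{eq:LT} controls $\int\omega\,d\nu_Z$. Since $\int\omega^{-1}d\nu_Z\le\|\mathfrak d\Psi\|^2$, it remains to show that $\||x_1|\Psi\|\le Z^C$.

Let $\Psi'$ be a ground state of the ion with $Z-1$ electrons, which exists by \cite{Zh}, and let $E'$ be its energy. Let $\Pi=\sum_m|u_m\rangle\langle u_m|$ project onto the first $n$ shells of $-\Delta-|x|^{-1}$. Its density is radial, its rank is $O(n^3)$, and $\Tr(-\Delta-|x|^{-1})\Pi=-n/2$. Moreover $\|\Delta\Pi\|+\|V(\cdot-y)\Pi\|\le C$, uniformly in $n$ and $y$. Put $\Psi_m=\sa(u_m)^*\Psi'$ and
$$
O=-\Delta_Z-\frac Z{|x_Z|}+\sum_{j<Z}V(x_j-x_Z).
$$
If $\mathsf t$ exchanges electrons $1$ and $Z$, then
$$
\langle\Psi_m,(H_Z-E')\Psi_m\rangle=\big\langle(1-(Z-1)\mathsf t)\,\Psi'\otimes u_m,\,O\,\Psi'\otimes u_m\big\rangle .
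$$
Sum over $m$. By Newton's theorem, the terms without $\mathsf t$ add up to at most $-n/2$. Among the terms with $\mathsf t$, the one containing $V(x_1-x_Z)$ is non-positive, since the kernel $\Pi(x,y)V(x-y)$ is positive definite. The others add up to
$$
-(Z-1)\Big\langle\Psi',\Big(-\Delta_1-\frac Z{|x_1|}+\sum_{1<j<Z}V(x_1-x_j)\Big)\Pi_1\Psi'\Big\rangle=O(Z^2).
$$
For $n$ a large multiple of $Z^2$, the total is at most $-1$. As $\sum_m\|\Psi_m\|^2\le Cn^3$, we obtain $E'-E_Z\ge cZ^{-6}$.

We finish as in \cite{HO}. For $w=\min\{|x_1|,t\}$, the eigenvalue equation gives
$$
1\ge\langle w\Psi,(H_Z-E_Z)w\Psi\rangle\ge(E'-E_Z)\|w\Psi\|^2-Z\|w\Psi\| .
$$
Hence $\|w\Psi\|\le CZ^7$, and we let $t\to\infty$.
\end{proof}

For $\omega>0$ we have
$$
\log\omega=\int_0^\infty\Big(1(\eta>1)-\frac{\eta^2}{\eta^2+\omega^2}\Big)\frac{d\eta}\eta .
$$
The bounds in \eqref{eq:Sres} show that $\log\omega$ is $\nu$-integrable, so $0<I_\infty<\infty$. Moreover,
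$$
\big|\log(I_Z/Z)-\log I_\infty\big|\le\int_0^\infty|S_Z(\eta)-S(\eta)|\frac{d\eta}\eta .
$$
Lemma~\ref{lm:moments} gives $S_Z(\eta)\le Z^C\eta$ and $1-S_Z(\eta)\le Z^C\eta^{-1}$. Together with \eqref{eq:Sres}, this bounds the part of the integral outside $[Z^{-C-1},Z^{C+1}]$ by $O(Z^{-1})$. The part inside is $O(Z^{-c}\log Z)$ by \eqref{eq:mainS}. After decreasing $c$ we obtain \eqref{eq:mainI}, and Theorem~\ref{thm:main} is proved.

\end{document}
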